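\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lap}{\lessapprox}

\title{Variance renormalisation in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

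\begin{document}
\maketitle

\begin{abstract}
We determine the limit as $\eps\to0$ of the It\^o equation
\[
\D_tu^\eps=\tfrac12\Delta u^\eps+\beta\,\eps|\log\eps|^{-1/4}\,g(u^\eps)\,\nabla\cdot\xi_\eps
\]
on $\R^2$, where $\xi_\eps$ is a vector space-time white noise mollified in space at scale $\eps$. The coefficient $g$ is a smooth bounded Morse function without zeros, and $\beta>0$ is arbitrary. The one-point laws converge to those of a diffusion, and the large-scale fluctuations to an Edwards--Wilkinson field. Both limits are governed by the maximal solution of $\D_qH=\frac12H\D_b^2H$ with initial value $(gg')^2$. A phase transition occurs that has no counterpart in one dimension: above a finite coupling the solution escapes from the critical points of $g$, which the equation with coefficient $gg'$ cannot do.
\end{abstract}

\tableofcontents

\section{Introduction}

A singular stochastic PDE may fail to have a limit because the variance of a Picard iterate diverges. Hairer \cite{H25} showed that a limit can then be recovered by giving the noise a vanishing prefactor, and that this limit is driven by a new white noise. Further instances were found in \cite{GT,GH,DG}. A model case is the It\^o equation
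\begin{equation}\label{eq:model}
\D_tu=\tfrac12\Delta u+\delta\,g(u)\,\phi_\eps*\xi
\end{equation}
on $\R^d$. Here $\xi$ is a space-time white noise, $\phi_\eps=\eps^{-d}\phi(\cdot/\eps)$, and $\int\phi=0$. The choice $\phi=\nabla\rho$, with $\rho$ a mollifier, gives $\phi_\eps*\xi=\eps\nabla\cdot\xi_\eps$.

The noise in \eqref{eq:model} averages out on large scales, but the second Picard iterate does not. It behaves like a white noise with coefficient
\[
\delta^2\eps^{1-d/2}\sqrt{c_\phi}\;\sigma(u),\qquad\text{where}\qquad
\sigma:=gg',\qquad c_\phi:=\frac1{(2\pi)^d}\int\frac{|\hat\phi(k)|^4}{|k|^2}\,dk .
\]
For $d=1$ this suggests $\delta=\eps^{-1/4}$. Dareiotis and Gerencs\'er \cite{DG} proved that the limit is then indeed the white-noise driven equation, with $g$ replaced by a multiple of $gg'$.

These results concern equations that are scaling subcritical when driven by white noise. For $d=2$ this fails. A multiplicative white noise has to be attenuated by $|\log\eps|^{-1/2}$, and there is no limiting SPDE. We are thus led to take $\delta=\beta|\log\eps|^{-1/4}$, and to compare \eqref{eq:model} with
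\begin{equation}\label{eq:white}
\D_tv=\tfrac12\Delta v+\sqrt{2\pi Q/|\log\eps|}\;\sigma(v)\,\rho_\eps*\xi,\qquad Q:=\frac{c_\phi\beta^4}{2\pi}.
\end{equation}
For linear $\sigma$, the one-point and Gaussian limits of \eqref{eq:white} were found in \cite{CSZ}. For nonlinear $\sigma$, Dunlap and Gu \cite{DGu} showed that the one-point limits solve a forward-backward SDE if $Q\operatorname{Lip}(\sigma)^2<1$. Its decoupling function satisfies
\begin{equation}\label{eq:PDE}
\D_qH=\tfrac12H\,\D_b^2H,\qquad H(0,\cdot)=\sigma^2 .
\end{equation}
Dunlap and Graham \cite{DGr1} extended this, under a growth condition, to all $Q$ up to which $\sqrt H$ stays Lipschitz. Gaussian fluctuations were obtained in \cite{Tao,DGr2}, and long-range correlated noise is treated in \cite{CD}.

For derivative noise in the plane, Drillick, Hou and Parekh \cite{DHP} recently proved that the linear equation converges, at critical coupling, to the stochastic heat flow. Their method rests on the moment formulae of linear flows. To our knowledge, no limit theorem for \eqref{eq:model} in $d=2$ is known for nonlinear $g$, even at small coupling.

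We prove such a theorem at every coupling. The main obstacle is that $\sigma$ vanishes at the critical points of $g$. There \eqref{eq:PDE} degenerates, $\sqrt H$ ceases to be Lipschitz in finite time, and the equation is known to admit several solutions \cite{BDU}. One therefore has to find out which solution the SPDE selects. Let $H^\eta$ be the bounded classical solution with initial value $\sigma^2+\eta$, and set
\[
H:=\lim_{\eta\downarrow0}H^\eta .
\]
This is the vanishing viscosity, or maximal, solution of \eqref{eq:PDE}, see \cite{BU}. It is bounded, continuous, and Lipschitz in $b$ (Lemma \ref{lem:PDE}).

\begin{assumption}\label{as}
The kernel $\phi:\R^2\to\R^\nu$ is smooth, supported in the unit ball and not identically zero, and $\int\phi=0$. The initial condition $\psi$ is bounded and Lipschitz. The function $g:\R\to\R$ and all its derivatives are bounded. Moreover, $g$ has no zeros, and $g''\ne0$ wherever $g'=0$.
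\end{assumption}

\begin{theorem}\label{thm:main}
Let Assumption \ref{as} hold and let $\beta>0$. Let $u^\eps$ be the It\^o solution of
\begin{equation}\label{eq:main}
\D_tu^\eps=\tfrac12\Delta u^\eps+\beta|\log\eps|^{-1/4}g(u^\eps)\,\phi_\eps*\xi,\qquad u^\eps_0=\psi,
\end{equation}
on $\R_+\times\R^2$, and let $\bar u$ solve $\D_t\bar u=\frac12\Delta\bar u$, $\bar u_0=\psi$. The following hold as $\eps\to0$.
\begin{enumerate}
\item[(i)] For $t>0$ and $x\in\R^2$, $u^\eps_t(x)$ converges in law to $\Xi_Q$, where $B$ is a Brownian motion and
\begin{equation}\label{eq:SDE}
d\Xi_s=\sqrt{H(Q-s,\Xi_s)}\,dB_s,\qquad\Xi_0=\bar u_t(x).
\end{equation}
\item[(ii)] The fields $\sqrt{|\log\eps|}\,(u^\eps-\bar u)$, tested at finitely many times against Schwartz functions, converge jointly in law to the solution of
\[
\D_t\mathcal U=\tfrac12\Delta\mathcal U+\sqrt{2\pi Q\,H(Q,\bar u)}\;\zeta,\qquad\mathcal U_0=0,
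\]
where $\zeta$ is a space-time white noise.
\end{enumerate}
\end{theorem}

The choice of the maximal solution has a visible effect.

\begin{theorem}\label{thm:transition}
In the setting of Theorem \ref{thm:main}, let $g'(a)=0$ and $\psi\equiv a$. There is a number $Q_*(a)$, satisfying
\[
0<\inf_{b\ne a}\frac{(b-a)^2}{\sigma(b)^2}\le Q_*(a)\le\frac1{\sigma'(a)^2}<\infty,
\]
with the following property. If $Q\le Q_*(a)$, then $\Xi_Q=a$ and $\mathcal U=0$. If $Q>Q_*(a)$, then $\Xi_Q$ has positive variance and $\mathcal U\neq0$.
\end{theorem}

\begin{remark}
The solution of \eqref{eq:white} started from $a$ is identically $a$. So the rule $g\leadsto gg'$ of \cite{DG} gives the wrong limit in the plane when $Q>Q_*(a)$. For $g(b)=\sqrt{3+2\cos b}$ one has $\sigma(b)=-\sin b$, and the transition occurs exactly at $Q_*=1$.
\end{remark}

\begin{remark}
The transition is caused by the next term in the Taylor expansion of $g$. At a critical point it produces an effective noise whose variance is of relative order $|\log\eps|^{-1/2}$. This vanishes in the limit, but it is large enough to play the role of $\eta$.
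\end{remark}

\begin{remark}
The starting point of the proof is the idea of \cite{DG}. The cancellation in the noise is moved onto increments of $g(u)$ inside It\^o's isometry, and a Taylor expansion around a frozen solution then exposes the new noise (Lemmata \ref{lem:apriori} and \ref{lem:noise}). The martingale across scales and equation \eqref{eq:PDE} come from \cite{DGu,DGr1}. Applying It\^o's formula to a solution of the decoupling PDE is classical \cite{MPY}, and so is identifying a limit through strict sub- and supersolutions \cite{BS}. The new ingredients are a quantitative comparison principle for the SPDE (Proposition \ref{prop:comp}) and a subsolution that crosses a critical point (Lemma \ref{lem:cross}).
\end{remark}

\begin{remark}
If $Q\sup(\sigma^2)''<2$, then Theorem \ref{thm:main} holds without any condition on the zeros or critical points of $g$, see Remark \ref{rem:small}. We do not treat unbounded $g$, nor zeros of $g$ at large coupling.
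\end{remark}

Section \ref{sec:notation} fixes the notation. Section \ref{sec:apriori} contains moment bounds that are uniform over all scales. In Section \ref{sec:limit} we identify the quadratic variation at each scale and deduce the two theorems. The facts needed about \eqref{eq:PDE} are proved in the appendix.

\subsection{Setup and notation}\label{sec:notation}

Let $\xi$ be an $\R^\nu$-valued space-time white noise with filtration $(\cF_t)$, and let $W=\sum_i\phi_i*\xi_i$. We write $P_r$ for the semigroup of $\frac12\Delta$, $p_r$ for its kernel, and
\[
Df(z):=\int\phi(y-z)f(y)\,dy .
\]
The operator $D$ annihilates constants. For predictable $f$, the martingale $\iint f_s(y)W(dy,ds)$ has bracket $\int\|Df_s\|_{L^2}^2\,ds$. Norms $\|\cdot\|_{L^p}$ refer to $\R^2$, and $\|\cdot\|_p$ to the probability space.

We work in microscopic units. With $\delta=\beta|\log\eps|^{-1/4}$, the field $u_t(x):=u^\eps_{\eps^2t}(\eps x)$ is a solution in the following sense, with $u_0=\psi(\eps\,\cdot)$ and a rescaled white noise.

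\begin{definition}
A solution is a predictable field $u$, with second moments bounded on bounded time intervals, such that
\[
u_t(x)=P_tu_0(x)+\delta\int_0^t\!\!\int p_{t-s}(x-y)g(u_s(y))\,W(dy,ds).
\]
\end{definition}

Since $W$ has bounded covariance, Picard iteration gives a unique solution, and all its moments are bounded on bounded time intervals. Set
\[
h=\frac{c_\phi\delta^4}{4\pi}=\frac{Q}{2|\log\eps|},\qquad
\ell=\lceil80|\log\delta|\rceil,\qquad
n_*=\lfloor2|\log\eps|\rfloor-\ell,\qquad q_n=(n-2\ell)h .
\]
In particular $e^{-\ell/2}\le\delta^{40}$. The objects we study are
\[
\lambda_t(x)=\frac{|Dg(u_t)(x)|^2}{c_\phi\delta^2},\qquad
M_n(t,x)=P_{e^n}u_{t-e^n}(x),\qquad N_n=\cA_n\lambda,
\]
where $\cA_n$ is convolution with a probability density on space-time:
\[
\cA_nf(t,x)=\int_{e^n}^{e^{n+1}}P_{r/2}f_{t-r}(x)\,\frac{dr}r .
\]
A triple $(n,t,x)$ is \emph{admissible} if $\ell\le n\le n_*$ and $t\ge e^{n+2}$. In that case $(k,t',y)$ is admissible for all $\ell\le k<n$ and all $(t',y)$ charged by $\cA_n$. All estimates are uniform over admissible triples and hold for $\eps$ small enough. Constants may depend on $g,\phi,\psi,\beta$ and on auxiliary parameters, but not on $\eps$. We write
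\begin{itemize}
\item $a\lesssim b$ if $a\le Cb$, and $a\lap b$ if $a\le\ell^Cb$, for some constant $C$;
\item $X=\cO(a)$ if $\|X\|_{m\ell^5}\lap a$ for every fixed $m\ge1$;
\item $X\preceq Y$, or $Y\succeq X$, if $\E(X-Y)^+\le\exp(-c\ell^5)$ for some constant $c>0$.
\end{itemize}
The symbol $\cO$ is multiplicative by H\"older's inequality. The relation $\preceq$ is transitive. It is preserved by $\cA_n$, by sums of at most $\delta^{-C}$ terms, and by multiplication with random variables taking values in $[0,\delta^{-C}]$. Markov's inequality gives
\begin{equation}\label{eq:markov}
X=\cO(a),\quad a\le1,\quad Y\ge0,\quad\|Y\|_2\lap1\qquad\Longrightarrow\qquad|X|\,Y\preceq\ell^Ca\,Y .
\end{equation}
For functions of $(q,b)$, primes denote derivatives in $b$.

We use the Burkholder--Davis--Gundy (BDG) inequality for continuous martingales with constant $C\sqrt p$ \cite{BY}. We also use the bound $\|\sum d_j\|_p\le Cp(\sum\|d_j\|_p^2)^{1/2}$, $p\ge2$, for martingale differences \cite{Bur}.

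\section{A priori estimates}\label{sec:apriori}

\subsection{Estimates for the solution}

Young's inequality and the identity $D(kf)(z)-k(z)Df(z)=\int\phi(y-z)(k(y)-k(z))f(y)\,dy$ give
\begin{align}
\|D(kf)\|_{L^2}&\lesssim\|kf\|_{L^1}\wedge\|kf\|_{L^2},\label{eq:young}\\
\|D(kf)-kDf\|_{L^2}&\lesssim\|\nabla k\|_{L^2}\|f\|_{L^\infty}.\label{eq:comm}
\end{align}
We also recall that $\|\nabla^jp_r\|^2_{L^2}\lesssim r^{-1-j}$ and that $p_r^2=(4\pi r)^{-1}p_{r/2}$.

\begin{lemma}\label{lem:apriori}
For $2\le p\le\delta^{-1}$ and all $t,x$ one has $\|Dg(u_t)(x)\|_p\lesssim\sqrt p\,\delta$. In particular $\|\lambda_t(x)\|_{p/2}\lesssim p$.
\end{lemma}

\begin{proof}
Fix $T$, and let $\Theta<\infty$ be the supremum of $\|u_t(x)-u_t(x')\|_p$ over $t\le T$ and $|x-x'|\le1$. Since $D$ annihilates constants, $\|Dg(u_t)(x)\|_p\lesssim\Theta$ for $t\le T$.

The kernel $k_r=p_r(x-\cdot)-p_r(x'-\cdot)$ satisfies $\|k_r\|_{L^1}\le2$, $\|k_r\|_{L^2}^2\lesssim r^{-2}$ and $\|\nabla k_r\|^2_{L^2}\lesssim r^{-3}$. Apply the BDG and Minkowski inequalities to $u_t(x)-u_t(x')$, using \eqref{eq:young} for $r\le1$ and \eqref{eq:comm} for $r\ge1$. This gives
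\[
\Theta^2\lesssim\eps^2+p\delta^2\Big(1+\int_1^\infty\big(\Theta^2r^{-2}+r^{-3}\big)\,dr\Big).
\]
As $p\delta^2\le\delta$, the term with $\Theta$ on the right can be absorbed. The resulting bound does not depend on $T$.
\end{proof}

For fixed $(t,x)$, let $M(r)=P_ru_{t-r}(x)$, so that $M_n=M(e^n)$. As $r$ decreases from $t$ to $0$, this is a continuous $(\cF_{t-r})$-martingale running from $P_tu_0(x)$ to $u_t(x)$. Its bracket has density
\[
\Gamma_r=\delta^2\big\|D\big(p_r(x-\cdot)g(u_{t-r})\big)\big\|_{L^2}^2 .
\]

\begin{corollary}\label{cor:bracket}
For $1\le p\le\delta^{-1}/2$ one has
\begin{equation}\label{eq:Gamma}
\|\Gamma_r\|_p\lesssim\frac{\delta^2}{(1+r)^2}+\frac{p\delta^4}{1+r}.
\end{equation}
For admissible $(n,t,x)$ one has
\begin{equation}\label{eq:block}
\int_{e^n}^{e^{n+1}}\Gamma_r\,dr=hN_n+\cO(\delta^{40}).
\end{equation}
\end{corollary}

\begin{proof}
For $r\le1$ use \eqref{eq:young}. For $r\ge1$, note that $\delta^2\|p_r(x-\cdot)Dg(u_{t-r})\|_{L^2}^2=hr^{-1}P_{r/2}\lambda_{t-r}(x)$. So \eqref{eq:comm} gives
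\[
\big|\sqrt{\Gamma_r}-\big(hr^{-1}P_{r/2}\lambda_{t-r}(x)\big)^{1/2}\big|\lesssim\delta r^{-1}.
\]
Together with Lemma \ref{lem:apriori}, this proves \eqref{eq:Gamma} and shows that $\Gamma_r=hr^{-1}P_{r/2}\lambda_{t-r}(x)+\cO(r^{-3/2})$. Integrating in $r$ gives \eqref{eq:block}.
\end{proof}

\begin{lemma}\label{lem:incr}
Let $(n,t,x)$ be admissible, $t'\in[t-e^{n+1},t]$ and $y\in\R^2$. For $\ell\vee(n-2\ell)\le k\le n$,
\begin{equation}\label{eq:incr1}
M_k(t',y)-M_n(t,x)=\cO\big(\delta^2(1+e^{-n/2}|x-y|)\big).
\end{equation}
If $n=\ell$, then also
\begin{equation}\label{eq:incr2}
u_{t'}(y)-M_\ell(t,x)=\cO\big(\delta(1+e^{-\ell/2}|x-y|)\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $s=t-e^{n+2}$ and $\tau=t'-s\in[e^{n+1},e^{n+2}]$. By \eqref{eq:Gamma} and BDG, both $M_k(t',y)-P_\tau u_s(y)$ and $M_n(t,x)-P_{t-s}u_s(x)$ are $\cO(\delta^2)$. For $n=\ell$ we similarly get $u_{t'}(y)-P_\tau u_s(y)=\cO(\delta)$.

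It remains to compare $P_\tau u_s(y)$ with $P_{t-s}u_s(x)=P_{t-t'}P_\tau u_s(x)$. For this it suffices to show that $\nabla P_\tau u_s=\cO(\delta^2e^{-n/2})$. In the mild formula for $\nabla P_\tau u_s$, the initial condition contributes at most $C\eps\lesssim\delta^2e^{-n/2}$, since $n\le n_*$. By \eqref{eq:comm} and Lemma \ref{lem:apriori}, the bracket of the stochastic integral is
\[
\cO\Big(\int_\tau^\infty\big(\delta^4r^{-2}+\delta^2r^{-3}\big)\,dr\Big)=\cO(\delta^4e^{-n}).\qedhere
\]
\end{proof}

\subsection{Averaging over scales}

\begin{lemma}\label{lem:av}
Let $(n,t,x)$ be admissible and $\ell\le k\le n-\ell$.
\begin{enumerate}
\item[(i)] Let $Z=\cO(1)$ be an adapted field with $\E[Z_{t'}(y)\,|\,\cF_{t'-e^{k+1}}]=0$ for all admissible $(k,t',y)$. Then $\cA_nZ=\cO(\delta^{40})$.
\item[(ii)] $\cA_nN_k=N_n+\cO(\delta^{40})$.
\item[(iii)] If $k\ge n-2\ell$ and $F\in C^2(\R)$ satisfies $|F''|\lap1$, then
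\[
\cA_n[F(M_k)]=F(M_n)+F'(M_n)\,\cO(\delta^2)+\cO(\delta^4).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\tau=e^{k+1}$ and $Y_r=r^{-1}\one_{[e^n,e^{n+1}]}(r)P_{r/2}Z_{t-r}(x)$. Then
\[
\cA_nZ=\int_0^\tau\sum_{j\ge0}Y_{s+j\tau}\,ds .
\]
For fixed $s$, the summands ordered by decreasing $j$ are martingale differences. At most $Ce^n/\tau$ of them are nonzero, and each is $\cO(e^{-n})$. Hence $\cA_nZ=\cO((\tau e^{-n})^{1/2})$.

(ii) Shifting the kernel of $\cA_n$ by $(r,y)$ changes it by at most $C(re^{-n}+|y|e^{-n/2})$ in $L^1(\R\times\R^2)$. So the kernels of $\cA_n\cA_k$ and $\cA_n$ differ by at most $Ce^{(k-n)/2}$ in this norm. Now use $\lambda=\cO(1)$.

(iii) Expand $F$ to second order around $M_n(t,x)$ and integrate \eqref{eq:incr1} against the kernel of $\cA_n$.
\end{proof}

\section{Identification of the limit}\label{sec:limit}

\subsection{The limiting noise}

For admissible $(\ell,t,x)$, let $\hat\lambda_t(x)=\E[\lambda_t(x)\,|\,\cF_{t-e^\ell}]$.

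\begin{lemma}\label{lem:noise}
There are constants $a_\eps\to1$ and $a'_\eps\to a'\in(0,\infty)$ such that, with $b=M_\ell(t,x)$,
\[
\hat\lambda_t(x)^{1/2}=\Big(a_\eps\,\sigma(b)^2+a_\eps'\,\delta^2\big(g''g^2\big)(b)^2\Big)^{1/2}+g'(b)\,\cO(\delta)+\cO(\delta^2).
\]
\end{lemma}

\begin{proof}
Let $\tau=e^\ell$ and $X(y)=\int_{t-\tau}^t\int p_{t-s}(y-z)W(dz,ds)$. This is a stationary Gaussian field independent of $\cF_{t-\tau}$. Its covariance has Fourier transform
\[
\hat C_\tau(k)=|\hat\phi(k)|^2|k|^{-2}\big(1-e^{-\tau|k|^2}\big).
\]
As $\tau\to\infty$, $\hat C_\tau$ increases to a limit that is integrable, because $\hat\phi(0)=0$. The limit is positive almost everywhere, because $\hat\phi$ is analytic.

For $|y-x|\le1$ we have
\[
u_t(y)-M_\ell(t,y)-\delta g(b)X(y)=\delta\int_{t-\tau}^t\!\int p_{t-s}(y-z)\big(g(u_s(z))-g(b)\big)W(dz,ds).
\]
By \eqref{eq:young} and \eqref{eq:incr2}, the bracket of the right-hand side is $\cO(\delta^4(1+\log\tau))=\cO(\delta^4)$. Also $M_\ell(t,y)=b+\cO(\delta^2)$ by \eqref{eq:incr1}. Therefore
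\[
u_t(y)=b+\delta g(b)X(y)+\cO(\delta^2).
\]
Expanding $g$ to second order around $b$ and applying $D$, we obtain
\[
\delta^{-1}Dg(u_t)(x)=\sigma(b)\,DX(x)+\tfrac\delta2\big(g''g^2\big)(b)\,D(X^2)(x)+g'(b)\,\cO(\delta)+\cO(\delta^2).
\]
Now take the second moment conditionally on $\cF_{t-\tau}$. The first two terms are orthogonal, since one is odd and the other even in $X$. Moreover,
\[
\E|DX|^2=\frac1{(2\pi)^2}\int|\hat\phi|^2\hat C_\tau\to c_\phi,\qquad
\E|D(X^2)|^2=\frac2{(2\pi)^4}\int|\hat\phi|^2\,(\hat C_\tau*\hat C_\tau),
\]
and the second quantity has a finite positive limit. By Jensen's inequality, the conditional $L^2$ norm of an $\cO(a)$ term is $\cO(a)$. The claim follows from the triangle inequality.
\end{proof}

\subsection{Sketch of the strategy}

By \eqref{eq:block}, the martingale $M$ gains bracket $hN_n$ at scale $n$. Theorem \ref{thm:main} will therefore follow once we show that $N_n\approx H(q_n,M_n)$. Lemma \ref{lem:noise} gives this at $q_n=0$. To propagate it, we show that $N_n$ stays below supersolutions and above subsolutions of \eqref{eq:PDE}.

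The upper bound is easy, since $H^\eta$ is smooth. For the lower bound, a fixed subsolution that vanishes at a critical point cannot become positive there. We need subsolutions that depend on $\eps$ and resolve the term of order $\delta^2$ in Lemma \ref{lem:noise}. The following terminology is convenient.

\begin{definition}
Let $I\subset[0,Q]$ be an interval. A function $F$ on $I\times\R$, possibly depending on $\eps$, is a \emph{minorant on $I$} if $N_n\succeq F(q_n,M_n)$ uniformly over admissible triples with $q_n\in I$. \emph{Majorants} are defined by the opposite inequality. A bounded function $F$ that does not depend on $\eps$ is an \emph{asymptotic minorant} if $F-\alpha$ is a minorant for every fixed $\alpha>0$. Functions defined only for $b$ in an interval are extended by zero.
\end{definition}

The zero function is a minorant, and so is the maximum of two minorants. Uniform limits of asymptotic minorants are asymptotic minorants.

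\begin{corollary}\label{cor:start}
On the interval $[0,\ell h]$ the following hold.
\begin{enumerate}
\item[(i)] For every $\alpha>0$, $\sigma^2-\alpha$ is a minorant and $\sigma^2+\alpha$ is a majorant.
\item[(ii)] For every compact interval $J$ there is $c>0$ such that $c(\sigma^2+\delta^2)\one_J$ is a minorant.
\end{enumerate}
\end{corollary}

\begin{proof}
Here $2\ell\le n\le3\ell$. Lemma \ref{lem:av}(i) gives $N_n=\cA_n\hat\lambda+\cO(\delta^{40})$. By Lemma \ref{lem:noise} and \eqref{eq:markov}, $|\hat\lambda-\sigma^2(M_\ell)|\preceq\alpha/2$. So (i) follows from Lemma \ref{lem:av}(iii).

For (ii), let $\chi$ be a smooth compactly supported cutoff equal to $1$ on $J$, and let $F=(\sigma^2+\delta^2)\chi^2$. On the support of $\chi$, Assumption \ref{as} gives $|g'|\lesssim|\sigma|$ and $\sigma^2+(g''g^2)^2\gtrsim1$. Lemma \ref{lem:noise} therefore yields $\hat\lambda\succeq cF(M_\ell)$. Since $|F'|\lesssim(\sigma^2+\delta^2)^{1/2}$, Lemma \ref{lem:av}(iii) gives
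\[
N_n\succeq cF(M_n)-\delta^{1/2}(\sigma^2(M_n)+\delta^2).
\]
Together with $N_n\ge0$, this proves (ii).
\end{proof}

\subsection{A comparison principle}

From now on $\Lambda=\ell^4$.

\begin{proposition}\label{prop:comp}
Let $I=[q_-,q_+]\subset[0,Q]$. Let $F,w,K$ be measurable functions on $I\times\R$, possibly depending on $\eps$, with $F$ smooth and $K$ a minorant on $I$. Assume the following.
\begin{enumerate}
\item[(a)] $\delta\lap w\lap1$, $|F|\lap w^2$, $|F'|\lap w$, and
\begin{equation}\label{eq:derivs}
|F''|\lesssim\ell^3,\qquad|\D_qF|+|\D_q^2F|\lap1,\qquad|F'''|+|\D_qF''|\lap\delta^{-1}.
\end{equation}
\item[(b)] $\D_qF\le\frac12FF''+\frac\Lambda2(K-F)^+-\Lambda^{-1}w^2$.
\item[(c)] $F(q_-,\cdot)$ is a minorant on $[q_-,q_-+\ell h]$.
\end{enumerate}
Then $F-\delta^{1/2}w^2$ is a minorant on $I$.

Similarly, let $F\in C_b^\infty([0,Q]\times\R)$ be independent of $\eps$, with $\D_qF\ge\frac12FF''+\alpha$ and $F(0,\cdot)\ge\sigma^2+\alpha$ for some $\alpha>0$. Then $F+\delta^{1/2}$ is a majorant on $[0,Q]$.
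\end{proposition}

\begin{proof}
A subscript $k$ on $F,F'',\D_qF,w,K$ denotes evaluation at $(q_k,M_k)$. Let $E_k=N_k-F_k$.

\emph{Step 1: one scale.} Apply It\^o's formula to $F(q_{k+1},M(r))$ as $r$ runs from $e^{k+1}$ to $e^k$. By \eqref{eq:Gamma} and BDG, $\sup_r|M(r)-M_k|=\cO(\delta^2)$ on this interval. So \eqref{eq:derivs} gives $\sup_r|F''(q_{k+1},M(r))-F_k''|=\cO(\delta)$. Using \eqref{eq:block} and Taylor's formula in $q$, we get
\[
F_k-F_{k+1}=Z_k+h\Big(\tfrac12F_k''N_k-\D_qF_k+\cO(\delta)N_k+\cO(\delta^4)\Big).
\]
Here $Z_k$ is the stochastic integral, which satisfies the hypotheses of Lemma \ref{lem:av}(i). With $\vartheta=1-\Lambda h\in(0,1)$, this reads
\begin{align}
E_{k+1}&=\vartheta E_k+hS_k+Z_k+(N_{k+1}-N_k),\label{eq:rec}\\
S_k&:=\big(\Lambda+\tfrac12F_k''+\cO(\delta)\big)N_k-\Lambda F_k-\D_qF_k+\cO(\delta^4).\label{eq:S}
\end{align}

\emph{Step 2: averaging.} Let $k_0$ be the first index with $q_{k_0}\in I$. Take $n\ge k_0+\ell$ with $q_n\in I$, and put $m=n-\ell$. Iterate \eqref{eq:rec} from $k_0$ to $m$ and apply $\cA_n$. There are at most $C\delta^{-4}$ steps. By Lemma \ref{lem:av}(i) and (ii), the last two terms of \eqref{eq:rec} contribute $\cO(\delta^{36})$ in total.

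By Lemma \ref{lem:av}(ii) and (iii), and since $\ell h|\D_qF|\lap\delta^4$,
\[
\cA_nE_m=E_n+w_n\cO(\delta^2)+\cO(\delta^4)=E_n+w_n^2\,\cO(\delta).
\]
Therefore
\begin{equation}\label{eq:duhamel}
E_n=\vartheta^{m-k_0}\cA_nE_{k_0}+h\sum_{k=k_0}^{m-1}\vartheta^{m-1-k}\cA_nS_k+w_n^2\,\cO(\delta).
\end{equation}

\emph{Step 3: Gronwall's inequality.} Let
\[
Y_k=(F_k-\delta^{1/2}w_k^2-N_k)^++(K_k-N_k)^+,
\]
so that $N_k\ge F_k+(K_k-F_k)^+-\delta^{1/2}w_k^2-Y_k$. Since $N_k\ge0$, \eqref{eq:markov} allows us to bound $S_k$ from below, in the sense of $\succeq$, by replacing $\cO(\delta)$ and $\cO(\delta^4)$ in \eqref{eq:S} with $-\ell^C\delta$ and $-\ell^C\delta^4$. The coefficient of $N_k$ then lies in $[\Lambda/2,2\Lambda]$. Hence, by (a) and (b),
\[
S_k\succeq\tfrac12F_kF_k''-\D_qF_k+\tfrac\Lambda2(K_k-F_k)^+-3\Lambda\delta^{1/2}w_k^2-2\Lambda Y_k\ge-2\Lambda Y_k .
\]
By (c), $E_k\succeq-\ell^C\delta^4$ for $k_0\le k<k_0+\ell$. In particular $Y_k\preceq0$ for these $k$. For larger $n$, \eqref{eq:duhamel} gives
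\[
E_n\succeq-\delta^{1/2}w_n^2-2\Lambda h\sum_{k=k_0}^{m-1}\cA_nY_k .
\]
Since $K$ is a minorant, the numbers $y_n=\sup_{t,x}\E Y_n$ thus satisfy
\[
y_n\le\exp(-c\ell^5)+2\Lambda h\sum_{k=k_0}^{n-1}y_k ,
\]
with $c$ independent of $n$. It follows that $y_n\le\exp(2Q\ell^4-c\ell^5)$, which proves the first claim.

For the second claim, \eqref{eq:duhamel} holds with $w=1$. With $Y_k=(E_k-\delta^{1/2})^+$, \eqref{eq:S} gives
\[
S_k\preceq\tfrac12F_kF_k''-\D_qF_k+3\Lambda\delta^{1/2}+2\Lambda Y_k\le2\Lambda Y_k .
\]
The first $\ell$ indices are covered by Corollary \ref{cor:start}(i), and we conclude as before.
\end{proof}

For functions that do not depend on $\eps$, the differential inequality is needed only where $F$ is not below a known minorant.

\begin{corollary}\label{cor:visc}
Let $I=[q_-,q_+]\subset[0,Q]$ and let $J$ be a compact interval. Let $F,K\in C(I\times J)$ be independent of $\eps$, with $K\ge0$ an asymptotic minorant on $I$. Assume that
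\begin{enumerate}
\item[(i)] $F<K$ on $I\times\D J$;
\item[(ii)] near each point of $\{F\ge K\}$, $F$ is $C^{1,2}$ and $\D_qF<\frac12FF''$;
\item[(iii)] $F(q_-,\cdot)$ is an asymptotic minorant on $[q_-,q_-+\ell h]$.
\end{enumerate}
Then $F$ is an asymptotic minorant on $I$.
\end{corollary}

\begin{proof}
Take a smooth cutoff $\chi$ equal to $1$ on a neighbourhood $U$ of the compact set $\{F\ge K\}$. Choose it supported away from $I\times\D J$ and inside the region described in (ii). For small $\alpha>0$ we have $F\le K-4\alpha$ on $(I\times J)\setminus U$. Also, approximating $F-\alpha$ in $C^{1,2}$ gives a smooth $F_\alpha$ with
\[
|F_\alpha-(F-\alpha)|\le\alpha/2,\qquad\D_qF_\alpha\le\tfrac12F_\alpha F_\alpha''-\alpha\qquad\text{on }\operatorname{supp}\chi .
\]
Apply Proposition \ref{prop:comp} to $\tilde F=\chi F_\alpha-(1-\chi)(1+\|F\|_\infty)$, with $w=1$ and the minorant $(K-\alpha)^+$. Condition (b) holds on $U$ by the above. It holds off $U$ because $(K-\alpha)^+-\tilde F\ge\alpha$ there and $\Lambda\to\infty$. Condition (c) holds because $\tilde F\le F-\alpha/2$. Since $\tilde F\vee K\ge F-2\alpha$, the claim follows by letting $\alpha\to0$.
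\end{proof}

Fix $\kappa\ge1$ such that $(\sigma^2)''\ge-2\kappa$, and set $K_0(q,b)=\sigma(b)^2/(1+\kappa q)$.

\begin{corollary}\label{cor:first}
On $[0,Q]$, $K_0$ is an asymptotic minorant, and $H^\eta+\alpha$ is a majorant for all $\eta,\alpha>0$.
\end{corollary}

\begin{proof}
Let $F=K_0-\alpha(1+q)$. Since $\frac12F''\ge-\kappa/(1+\kappa q)$ and $F^+\le K_0$,
\[
\tfrac12FF''+\tfrac\Lambda2F^-\ge\tfrac12F^+F''\ge\D_qK_0=\D_qF+\alpha .
\]
So Proposition \ref{prop:comp} applies with $K=0$ and $w=1$, where (c) comes from Corollary \ref{cor:start}(i). For the second claim take $F=H^\eta+\alpha e^{Bq}$ with $B=1+\sup|(H^\eta)''|$. Then $\D_qF-\frac12FF''\ge\alpha$, and $\alpha$ is arbitrary.
\end{proof}

\subsection{Crossing a critical point}

The next lemma shows that a critical point can trap the solution only as long as the lower bounds vanish quadratically there.

\begin{lemma}\label{lem:cross}
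Let $g'(a)=0$ and $0\le q_1<Q$. Let $k\ge0$ be a continuous function on a compact interval around $a$, with $k''$ bounded below in the sense of distributions. Assume that $k$ is an asymptotic minorant on $[q_1,Q]$ and that
\[
\limsup_{b\to a}\frac{k(b)}{(b-a)^2}=\infty .
\]
Then for every $s\in(0,Q-q_1)$ there is $c>0$ such that $c\one_{\{|b-a|\le c\}}$ is a minorant on $[q_1+s,Q]$.
\end{lemma}

\begin{proof}
We take $a=0$. The claim is clear if $k(0)>0$, so let $k(0)=0$.

\emph{Step 1: localisation.} Fix $\varrho\in(0,1]$ and $I=[q_-,Q]$. Let $\Phi(q,z)$ be a smooth function on $I\times[-\frac14,\frac14]$ that satisfies \eqref{eq:derivs} and
\begin{equation}\label{eq:Phi}
z^2+\delta^2\lesssim\Phi\lesssim1,\qquad|\Phi'|\lap\sqrt\Phi,\qquad\D_q\Phi\le\tfrac12\Phi\Phi''-c\Phi .
\end{equation}
Put $F(q,b)=\varrho^2\Phi(q,b/\varrho)$ and $\mathcal R=\{\varrho/5\le|b|\le\varrho/4\}$. The last inequality in \eqref{eq:Phi} is invariant under this scaling. Suppose that
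\begin{equation}\label{eq:bdry}
\begin{gathered}
F(q_-,\cdot)\text{ is a minorant on }[q_-,q_-+\ell h],\\
K:=(F+c')\one_{\mathcal R}\text{ is a minorant on }I\text{ for some }c'>0.
\end{gathered}
\end{equation}
We claim that $\frac12F\one_{\{|b|\le\varrho/5\}}$ is then a minorant on $I$.

Take a smooth cutoff $\chi(b)$, equal to $1$ for $|b|\le\varrho/5$ and supported in $|b|<\varrho/4$. Apply Proposition \ref{prop:comp} to $\tilde F=\chi F-(1-\chi)$ with $w^2=\chi F+1-\chi$. Conditions (a) and (c) are immediate. For $|b|<\varrho/5$, condition (b) follows from \eqref{eq:Phi}. Elsewhere $K-\tilde F\ge c'\wedge1$, while $\D_q\tilde F-\frac12\tilde F\tilde F''\lesssim\ell^3=o(\Lambda)$, so (b) holds again. This proves the claim.

\emph{Step 2: a floor of height $\delta^2$.} Near $0$ we have $\sigma(b)^2\gtrsim b^2$, because $\sigma'(0)=g(0)g''(0)\ne0$. Take $q_-=0$ and $\Phi=c(z^2+\delta^2)$, with $\varrho$ and $c$ small. Then \eqref{eq:Phi} holds, and \eqref{eq:bdry} follows from Corollaries \ref{cor:start}(ii) and \ref{cor:first}. Hence there are $c_1,r_0>0$ such that
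\begin{equation}\label{eq:floor}
2c_1(b^2+\delta^2)\one_{\{|b|\le r_0\}}\quad\text{is a minorant on }[0,Q].
\end{equation}

\emph{Step 3: a steep slope next to $0$.} There are points $r\to0$ along which $k(r)/r^2\to\infty$. Reflecting the construction if necessary, we assume $r>0$. Put $\varrho=\sqrt{k(r)}$ and $\gamma_0=r/\varrho$. Both tend to $0$ along the sequence. The function $k(b)+Cb^2$ is convex and vanishes at $0$, so $k(b)\ge bk(r)/r-Cb^2$ for $b\ge r$. For small $r$ this gives
\begin{equation}\label{eq:slope}
k(\varrho z)\ge\varrho^2\,\frac z{2\gamma_0},\qquad\gamma_0\le z\le1 .
\end{equation}
We will fix $r$, independently of $\eps$, so that $\gamma_0$ is sufficiently small and $\varrho\le r_0\wedge1$.

\emph{Step 4: a front that passes through $0$.} Let $\omega$ be smooth and nondecreasing, with $\omega=0$ on $(-\infty,1]$ and $\omega=1$ on $[2,\infty)$. Put $y_0=\delta\ell^{-2}$. Define $f$ on $(-\infty,1/e]$ by $f(y)=0$ for $y\le0$ and
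\[
f''(y)=\omega(y/y_0)\,|\log y|^3,\qquad0<y\le1/e .
\]
Then $0\le f''\lesssim\ell^3$ and $|f'''|\lap\delta^{-1}$. For $0<y\le1/e$ we have, with universal constants,
\begin{equation}\label{eq:f}
f'(y)\le16\,yf''(y),\qquad f(y)\lesssim y,\qquad y^2|\log y|^3\lesssim f(y)+\delta^2 .
\end{equation}
The first two bounds follow from $\int_0^y|\log v|^3dv\le16y|\log y|^3$ and the monotonicity of $\omega$. For the third, $f(y)\ge y^2|\log y|^3/8$ if $y\ge4y_0$, and $y^2|\log y|^3\lesssim\delta^2$ otherwise.

Let $\gamma(q)$ solve
\[
\dot\gamma=-c_2\,\omega\big(3+\gamma/\gamma_0\big)\,\mu|\log\mu|^{3/2},\qquad\mu=(\gamma^2+\delta^2)^{1/2},\qquad\gamma(q_1)=\gamma_0,
\]
where $c_2>0$ is chosen below. Then $\gamma$ is nonincreasing and stays in $[-2\gamma_0,\gamma_0]$. It reaches $-\gamma_0$ within time
\begin{equation}\label{eq:time}
\frac2{c_2}\int_0^{\gamma_0}\frac{dv}{v|\log v|^{3/2}}=\frac4{c_2}|\log\gamma_0|^{-1/2},
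\end{equation}
uniformly in small $\delta$. On $[q_1,Q]\times[-\frac14,\frac14]$ define
\[
\Phi(q,z)=c_1(z^2+\delta^2)+f(y),\qquad y=z-\gamma(q).
\]

We check \eqref{eq:Phi}. If $y>0$, then \eqref{eq:f} and $\gamma^2\le2z^2+2y^2$ give
\begin{equation}\label{eq:key}
\Phi\gtrsim\mu^2+y^2|\log y|^3\gtrsim y\,\mu|\log\mu|^{3/2},
\end{equation}
with constants depending only on $c_1$. For $y\le\sqrt\mu$, the second inequality follows from the arithmetic-geometric mean inequality and $|\log y|\ge\frac12|\log\mu|$. For $y>\sqrt\mu$, it follows from $y^2\ge y\sqrt\mu$. We can thus choose $c_2$, depending only on $c_1$, so that $32y|\dot\gamma|\le\Phi$. Then, for all $y$,
\[
\D_q\Phi=|\dot\gamma|f'(y)\le\tfrac12\Phi f''(y)=\tfrac12\Phi\Phi''-c_1\Phi .
\]
Next, $|\Phi'|\lap|z|+y^+\lesssim\sqrt\Phi$ by \eqref{eq:key}. The bounds \eqref{eq:derivs} follow from those on $f$ and from $|\dot\gamma|+|\ddot\gamma|\lap1$.

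We check \eqref{eq:bdry} with $q_-=q_1$. Where $z\le\gamma(q)$, we have $F\le c_1(b^2+\delta^2)$, which is half of the minorant \eqref{eq:floor}. Where $z\ge\gamma_0$, \eqref{eq:f} gives $\Phi\le Cz$ with $C$ independent of $\gamma_0$. For small $\gamma_0$, \eqref{eq:slope} then shows that $F\le k/2$ and $k\ge\varrho^2/2$ there. These two cases cover the initial time and the set $\mathcal R$, so \eqref{eq:bdry} holds.

Finally, take $\gamma_0$ so small that \eqref{eq:time} is at most $s$. For $q\ge q_1+s$ and $|z|\le\gamma_0/2$ we then have $\Phi\ge f(\gamma_0/2)\ge\gamma_0^2/32$. The lemma follows from Step 1.
\end{proof}

\subsection{Convergence of the bracket}

We first work on a bounded interval. For $R>0$ with $\sigma(\pm R)\ne0$, let $H_R$ be the solution of \eqref{eq:PDE} on $[-R,R]$ with boundary values $K_0$ that is constructed in Lemma \ref{lem:PDE}.

\begin{lemma}\label{lem:lower}
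$H_R$ is an asymptotic minorant on $[0,Q]$.
\end{lemma}

\begin{proof}
Let $J=[-R,R]$, and let $\bar q$ be the supremum of those $q\le Q$ for which $H_R$ is an asymptotic minorant on $[0,q]$.

\emph{Step 1: lower bounds persist.} We show that $H_R$ is an asymptotic minorant on $[0,\bar q]$, and that
\[
K_1(q,b):=\frac{1+\kappa\bar q}{1+\kappa q}H_R(\bar q,b)
\]
is one on $[\bar q,Q]$. If $\bar q=0$, this is Corollary \ref{cor:first}. Otherwise take $q_1<\bar q$ and $\alpha>0$, and put
\[
F(q,b)=\frac{1+\kappa q_1}{1+\kappa q}H_R^\eta(q_1,b)-\alpha(1+q).
\]
We apply Corollary \ref{cor:visc} on $[q_1,Q]\times J$ with $K=K_0$. Conditions (i) and (iii) hold for small $\eta$. Lemma \ref{lem:PDE}(ii) gives $\frac12F''\ge-\kappa/(1+\kappa q)$. Hence $\frac12FF''\ge\D_qF+\alpha$ wherever $F\ge0$, which gives (ii). Now let $\eta\to0$, then $\alpha\to0$, then $q_1\uparrow\bar q$, and use the uniform continuity of $H_R$.

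It remains to show that $\bar q=Q$. Suppose that $\bar q<Q$.

\emph{Step 2: two kinds of critical points.} There are finitely many critical points of $g$ in $J$, and they are exactly the zeros of $\sigma$ in $J$. Call such a point $a$ \emph{quiet} if $H_R(\bar q,b)\le A(b-a)^2$ on $J$ for some $A$. Fix one $A$ for all quiet points, and choose $0<s_0\le(2A)^{-1}\wedge(Q-\bar q)$. By Lemma \ref{lem:PDE}(iv), $H_R''$ is bounded on punctured neighbourhoods of the quiet points up to time $\bar q+s_0$.

At every other critical point, Lemma \ref{lem:cross} applies with $q_1=\bar q$ and $k=H_R(\bar q,\cdot)/(1+\kappa Q)$. Fix $s\in(0,s_0)$ and let $I=[\bar q+s,\bar q+s_0]$. Since $K_1\ge K_0$ on $J$, we obtain a continuous asymptotic minorant $K\ge K_1$ on $I\times J$ that is positive except at the quiet points.

\emph{Step 3: comparison with a delayed solution.} Let $\theta=(1+2\kappa s)^{-1}$ and
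\[
\tilde H(q,b)=\theta H_R\big(\bar q+\theta(q-\bar q-s),b\big).
\]
This function solves $\D_q\tilde H=\frac12\tilde H\tilde H''$ where it is positive. At $q=\bar q+s$ we have $\tilde H\le K_1$. At $b=\pm R$ we have $\tilde H\le\sigma^2/(1+\kappa q+\kappa s)<K$.

We claim that $\tilde H''$ is bounded on $\{\tilde H>K\}$. Near the quiet points this was shown in Step 2. The rest of this set is contained in a compact subset of $\{\tilde H>0,\ |b|<R\}$, where Lemma \ref{lem:PDE}(iii) applies.

Let $B$ exceed this bound, and let $F=\tilde H-\alpha e^{Bq}$ with $\alpha>0$. On $\{F\ge K\}\subset\{\tilde H>K\}$,
\[
\D_qF-\tfrac12FF''=\alpha e^{Bq}\big(\tfrac12\tilde H''-B\big)<0 .
\]
By Corollary \ref{cor:visc} and $\alpha\to0$, $\tilde H$ is an asymptotic minorant on $I$.

As $s\to0$, both $\sup_{I\times J}|\tilde H-H_R|$ and $\sup_{[\bar q,\bar q+s]\times J}|K_1-H_R|$ tend to $0$. So $H_R$ is an asymptotic minorant on $[0,\bar q+s_0]$, which contradicts the definition of $\bar q$.
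\end{proof}

\begin{proposition}\label{prop:bracket}
For every $T>0$, as $\eps\to0$,
\[
\sup\E\,|N_n-H(q_n,M_n)|\to0,
\]
where the supremum is over admissible triples with $n\ge2\ell$ and $t\le T\eps^{-2}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:PDE}, $H^\eta\to H$ and $H_R\to H$ locally uniformly. So Corollary \ref{cor:first} and Lemma \ref{lem:lower} give the claim on the event $\{|M_n|\le L\}$, for every fixed $L$. By Lemma \ref{lem:apriori} and \eqref{eq:Gamma}, $\|N_n\|_2+\|M_n\|_2\lesssim1$ for $t\le T\eps^{-2}$. The complementary event therefore contributes at most $C/L$.
\end{proof}

\begin{remark}\label{rem:small}
The conditions on the zeros and critical points of $g$ entered the proof of Proposition \ref{prop:bracket} only through Corollary \ref{cor:start}(ii) and Lemmata \ref{lem:cross} and \ref{lem:lower}. If $Q\sup(\sigma^2)''<2$, these can be bypassed. By Lemma \ref{lem:PDE}(vi), $(H^\eta)''$ is then bounded above on $[0,Q]\times\R$, uniformly in $\eta$. For a large $B$ independent of $\eta$, Proposition \ref{prop:comp} applies to $F=H^\eta-2\eta e^{Bq}$ with $K=0$ and $w=1$. Hence $H$ is an asymptotic minorant, and Proposition \ref{prop:bracket} and Theorem \ref{thm:main} hold.
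\end{remark}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Consider the martingale $M(r)$ at the point $(t\eps^{-2},x\eps^{-1})$. It runs from $\bar u_t(x)$ to $u^\eps_t(x)$. For $s\in[0,Q]$ put
\[
\Xi^\eps_s=M(r_s),\qquad r_s=\exp\big((n_*+1-s/h)\vee2\ell\big).
\]
By \eqref{eq:Gamma}, the second moments of $\Xi^\eps_0-\bar u_t(x)$ and of $u_t^\eps(x)-\Xi^\eps_Q$ are at most $C(\delta^2+\ell h)$, which tends to $0$. Also by \eqref{eq:Gamma}, the density of $\langle\Xi^\eps\rangle$ is bounded in $L^2(\Omega)$. So $\|\Xi^\eps_s-\Xi^\eps_{s'}\|_4\lesssim|s-s'|^{1/2}$, and $\Xi^\eps$ is tight in $C([0,Q])$.

For $2\ell\le n\le n_*$, the scales $r\in[e^n,e^{n+1}]$ correspond to an $s$-interval of length $h$, on which $|Q-s-q_n|\lesssim\ell h$. By \eqref{eq:block}, Proposition \ref{prop:bracket} and the uniform continuity of $H$,
\[
\langle\Xi^\eps\rangle_s-\int_0^sH(Q-s',\Xi^\eps_{s'})\,ds'\to0\qquad\text{in }L^1(\Omega).
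\]
Every limit point therefore solves the martingale problem for \eqref{eq:SDE}. The coefficient $\sqrt H$ is bounded and $\frac12$-H\"older in $b$, uniformly in $q$. So the solution is unique in law by the Yamada--Watanabe theorem \cite{YW}.

(ii) Take times $t_i\le T$ and Schwartz functions $\varphi_i$, and put $k_s=\sum_i\one_{\{0\le s\le t_i\}}P_{t_i-s}\varphi_i$. The random variable
\[
\sqrt{|\log\eps|}\sum_i\int(u^\eps_{t_i}-\bar u_{t_i})\varphi_i
\]
is the terminal value of a continuous martingale. By \eqref{eq:comm} and Lemma \ref{lem:apriori}, its bracket at time $t\le T$ equals
\[
2\pi Q\int_0^t\!\!\int k_s(x)^2\,\lambda_{s\eps^{-2}}(x\eps^{-1})\,dx\,ds+o(1)\qquad\text{in }L^1(\Omega).
\]
In macroscopic units, $\cA_{n_*}$ is an approximate identity. Since $\E\lambda\lesssim1$ and $k^2$ is integrable, we may discard the times $s<\eps^2e^{n_*+2}$ and replace $\lambda$ by $N_{n_*}$, at a cost $o(1)$.

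By \eqref{eq:Gamma}, $M_{n_*}(s\eps^{-2},x\eps^{-1})\to\bar u_s(x)$ in $L^2(\Omega)$. Proposition \ref{prop:bracket} then shows that the bracket converges in $L^1(\Omega)$ to
\[
2\pi Q\int_0^t\!\!\int k_s(x)^2H(Q,\bar u_s(x))\,dx\,ds .
\]
This limit is deterministic, so the martingale central limit theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}]
Take $a=0$ and define $Q_*=\sup\{q:H(q,0)=0\}$. By Lemma \ref{lem:PDE}(ii) and continuity, $H(q,0)=0$ if and only if $q\le Q_*$. If $Q\le Q_*$, then $\Xi\equiv0$ solves \eqref{eq:SDE}, and $\mathcal U=0$. If $Q>Q_*$, then $H(Q,0)>0$. Hence $\mathcal U\ne0$ and $\operatorname{Var}\Xi_Q=\E\int_0^QH(Q-s,\Xi_s)\,ds>0$.

The lower bound on $Q_*$ is Lemma \ref{lem:PDE}(iv) with $R=\infty$ and $q_1=0$.

For the upper bound, suppose that $H(q,0)=0$ for $q\le q_1$. Fix $\theta\in(0,1)$ and $r>0$ such that $\sigma^2\gtrsim b^2$ on $[-r,r]$. Let $c_\theta=(1-\theta)(2-\theta)$. For $\rho\ge0$ put
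\[
\varphi_\rho(b)=c_\theta\int_0^r(v-|b|)^+(v+\rho)^{\theta-3}\,dv .
\]
For $\rho>0$, $\varphi_\rho''$ equals $c_\theta(|b|+\rho)^{\theta-3}\one_{\{|b|<r\}}$ minus a point mass at $0$. Moreover, $\varphi_\rho\uparrow\varphi_0\le|b|^{\theta-1}$ as $\rho\downarrow0$.

Test the equation $\D_q\log H^\eta=\frac12(H^\eta)''$ against $\varphi_\rho$ and let $\eta\to0$. The point mass drops out because $H(\cdot,0)=0$. Then let $\rho\to0$. On the left, both limits are justified by $b^2\lesssim H\le H^\eta\lesssim1$. On the right we use monotone convergence. For $q\le q_1$ we obtain
\[
\int\varphi_0\log\frac{H(q,b)}{\sigma(b)^2}\,db=\frac{c_\theta}2\int_0^q\!\!\int_{-r}^r|b|^{\theta-3}H\,db\,dq'\ge\frac{c_\theta}2\int_0^q\!\!\int\varphi_0\,\frac H{b^2}\,db\,dq' .
\]
Let $y(q)$ be the average of $\log(H(q,b)/b^2)$ with respect to the weight $\varphi_0$. This function is bounded on $[0,q_1]$. By Jensen's inequality,
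\[
y(q)\ge y(0)+\frac{c_\theta}2\int_0^qe^{y(q')}\,dq' ,
\]
which forces $q_1\le2e^{-y(0)}/c_\theta$. As $r\to0$ we have $e^{y(0)}\to\sigma'(0)^2$. Letting $\theta\to0$ gives $q_1\le\sigma'(0)^{-2}$.
\end{proof}

\appendix
\section{Auxiliary results on the limiting PDE}

Let $\kappa\ge1$ satisfy $(\sigma^2)''\ge-2\kappa$. Let $R=\infty$, or let $R<\infty$ with $\sigma(\pm R)\ne0$. For $\eta\in(0,1]$, consider $\D_qH=\frac12HH''$ on $(0,\infty)\times(-R,R)$, with values $(\sigma^2+\eta)/(1+\kappa q)$ on the parabolic boundary. These data are a subsolution, and constants are solutions. So the problem is uniformly parabolic on bounded time intervals.

We use the following classical facts \cite[Chapters IV--VI]{LSU}. There is a unique bounded positive solution $H^\eta_R$, continuous up to the boundary and smooth on $[0,\infty)\times(-R,R)$. It obeys the comparison principle and the Schauder estimates, which are local in $b$ and valid up to $q=0$. For $R=\infty$ it is the function $H^\eta$ of the introduction, and all its derivatives are bounded on bounded time intervals.

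The estimates below are of a standard type for this equation. Part (ii) uses the scaling argument of \cite{BC}.

\begin{lemma}\label{lem:PDE}
As $\eta\downarrow0$, $H_R^\eta$ decreases to a continuous function $H_R$, with $H_\infty=H$. The convergence is uniform on compact sets, including the boundary. Moreover:
\begin{enumerate}
\item[(i)] $K_0\le H_R\le\|\sigma\|_\infty^2$, and $H_R=K_0$ on the parabolic boundary.
\item[(ii)] $(1+\kappa q)H_R^\eta$ is nondecreasing in $q$, and $(H^\eta_R)''\ge-2\kappa/(1+\kappa q)$. The same holds for $H_R$ in the sense of distributions. The function $H$ is uniformly Lipschitz in $b$ and uniformly continuous.
\item[(iii)] $H_R$ is a smooth solution on $\{H_R>0,\ |b|<R\}$.
\item[(iv)] Let $|a|<R$, and suppose that $H_R(q_1,b)\le A(b-a)^2$ for all $b$. Then
\[
H_R(q,b)\le\frac{A(b-a)^2}{1-A(q-q_1)},\qquad q_1\le q<q_1+1/A .
\]
If also $\sigma'(a)\ne0$, then $H_R''$ is bounded on $[0,q_1+(2A)^{-1}]\times\{0<|b-a|\le r\}$ for some $r>0$.
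\item[(v)] $H_R\to H$ locally uniformly as $R\to\infty$.
\item[(vi)] With $S=\sup(\sigma^2)''$, one has $(H^\eta)''\le S/(1-Sq/2)$ as long as $Sq<2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Comparison gives monotonicity in $\eta$ and the bounds
\[
\frac{\sigma^2+\eta}{1+\kappa q}\le H_R^\eta\le H^\eta\le\|\sigma\|_\infty^2+\eta .
\]
This proves (i).

For $s>0$ and $\theta=(1+\kappa s)^{-1}$, the function $\theta H_R^\eta(\theta q,b)$ is again a solution. On the parabolic boundary it equals $(\sigma^2+\eta)/(1+\kappa s+\kappa q)$, which is at most $H^\eta_R(q+s,b)$. Hence $H_R^\eta(q+s,b)\ge\theta H_R^\eta(\theta q,b)$ everywhere. Differentiating at $s=0$ gives
\[
\tfrac12(H_R^\eta)''=\D_q\log H_R^\eta\ge-\frac\kappa{1+\kappa q}.
\]
The same argument, with the supersolution $(\sigma^2+\eta)/(1-Sq/2)$ and $\theta=(1-Ss/2)^{-1}$, proves (vi).

Bounded semiconvex functions are Lipschitz away from the boundary. So $(H_R^\eta)'$ is bounded there, uniformly in $\eta$. Write the equation as $2\D_qH=(HH')'-(H')^2$ and test it against a mollifier of width $|q-q'|^{1/2}$. This gives a uniform $\frac12$-H\"older bound in $q$ over time differences at most $1$. Thus $H_R$ is continuous in the interior, and (ii) follows. Near the lateral boundary, $H_R$ lies between $K_0$ and $H_R^\eta$ for every $\eta$, so it is continuous there too. Dini's theorem gives the uniform convergence, and Schauder estimates give (iii).

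For (iv), we have $H_R^\eta(q_1,b)\le A(b-a)^2+\alpha_\eta$ with $\alpha_\eta\to0$. The function $(A(b-a)^2+\alpha_\eta)/(1-A(q-q_1))$ is an exact solution, and it dominates the lateral data. Comparison gives the first claim.

Together with (i) and (ii), the first claim shows that $H_R$ is bounded above and below by multiples of $(b-a)^2$ near $a$, up to time $q_1+(2A)^{-1}$. On $\frac12\le|z|\le4$, the functions $\rho^{-2}H_R(q,a+\rho z)$ are therefore solutions that are bounded above and below and semiconvex, uniformly in small $\rho$. As before, they are locally uniformly H\"older continuous. Their initial values are uniformly smooth. Schauder estimates bound their second derivatives on $1\le|z|\le2$, which proves the second claim.

For (v), let $d=\log H^\eta-\log H_R^\eta\ge0$. Then
\[
\D_qd=\tfrac12(H^\eta-H^\eta_R)'',\qquad0\le H^\eta-H_R^\eta\lesssim d\wedge1,\qquad d(0,\cdot)=0 .
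\]
Let $\varphi=\chi/\cosh b$, where the smooth cutoff $\chi$ equals $1$ for $|b|\le R-2$ and $0$ for $|b|\ge R-1$. We can arrange that $|\varphi''|\lesssim\varphi+e^{-R}\one_{\{R-2\le|b|\le R\}}$. Gronwall's inequality gives $\int\varphi\,d(q,b)\,db\lesssim e^{-R}$ on bounded time intervals, uniformly in $\eta$. Hence $\int\varphi\,(H-H_R)\,db\lesssim e^{-R}$, and the uniform Lipschitz bound proves (v).
\end{proof}

\end{document}
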